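\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=31mm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introA}{Theorem~\ref{thm:tower}}
\newtheorem*{introB}{Theorem~\ref{thm:grope}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cW{\mathcal{W}}
\def\sm{\smallsetminus}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Solvable cobordism and Whitney tower concordance]
{Solvable cobordism determines symmetric Whitney tower concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}
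\subjclass[2020]{57K10, 57K40, 57N70}
\keywords{Whitney towers, Gropes, Solvable filtration, Link concordance}

\begin{abstract}
We prove that a knot or link is $h$-solvable in the sense of Cochran, Orr and Teichner if and only if it bounds a symmetric Whitney tower of height $h+2$ in the 4-ball. More generally, two links with arbitrary linking numbers are height $h+2$ Whitney tower concordant if and only if their exteriors are spin $h$-solvably cobordant as bordered 3-manifolds. We also show that $(h+\frac12)$-solvability produces a grope of height $h+2$. Consequently the solvable, Whitney tower and grope filtrations have the same intersection. For knots and $h\le 1.5$, all three filtrations agree.
\end{abstract}

\maketitle

\section{Introduction}

Cochran, Orr and Teichner \cite{COT} introduced three ways of saying that a knot or link is close to being slice. It may bound a symmetric \emph{grope} of height $h$ in $D^4$, it may bound a symmetric \emph{Whitney tower} of height $h$ in $D^4$, or it may be \emph{$h$-solvable}. Here $h$ is a half-integer. Denote the corresponding sets of links by $\cG_h$, $\cW_h$ and $\cF_h$. By \cite{COT} and work of Schneiderman \cite{Sch},
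\[
\cG_{h+2}\subset \cW_{h+2}\subset \cF_h .
\]

The first two conditions concern 2-complexes in the 4-ball. The third asks only for some 4-manifold, bounded by the zero-surgery, whose twisted intersection form has a certain shape. Its fundamental group and second homology may be arbitrarily large. The higher order obstructions of \cite{COT,CT,CHL} are all derived from this weakest condition. It has been an open problem since \cite{COT} whether anything is lost in passing to it, that is, whether the inclusions can be reversed.

In this article we show that the second inclusion is always an equality, and that the first can be reversed at the cost of one half in the height.

\subsubsection*{Solvable cobordism and Whitney tower concordance}

We work in the framework of Cha \cite{Cha}, who replaced the zero-surgery by the link exterior, regarded as a bordered 3-manifold. This allows two links with any linking numbers to be compared. He showed that a Whitney tower concordance of height $h+2$ gives a spin $h$-solvable cobordism between the exteriors, and used this to obstruct Whitney tower concordance. We prove that the solvable cobordism class of the exterior is a complete invariant.

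\begin{introA}
Let $h\in\frac12\Z_{\ge0}$.
\begin{enumerate}
\item A link is $h$-solvable if and only if it bounds a Whitney tower of height $h+2$ in $D^4$. That is, $\cF_h=\cW_{h+2}$.
\item Two links are height $h+2$ Whitney tower concordant if and only if their exteriors are spin $h$-solvably cobordant.
\end{enumerate}
\end{introA}

\subsubsection*{Gropes}

For gropes we give a homological criterion (Theorem~\ref{thm:criterion}), from which we deduce the following.

\begin{introB}
Let $h\in\frac12\Z_{\ge0}$.
\begin{enumerate}
\item Every $(h+\frac12)$-solvable link bounds a grope of height $h+2$ in $D^4$. Two links with spin $(h+\frac12)$-solvably cobordant exteriors are height $h+2$ grope concordant.
\item For knots and $h\le1.5$, the same holds with $h$ in place of $h+\frac12$.
\end{enumerate}
\end{introB}

Thus for knots, and for links with any number of components,
\[
\cF_{h+\frac12}\subset\cG_{h+2}\subset\cW_{h+2}=\cF_h,
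\qquad\text{and so}\qquad
\bigcap_h\cG_h=\bigcap_h\cW_h=\bigcap_h\cF_h .
\]
For links the shift by one half cannot be removed (Remark~\ref{rem:sharp}). We do not determine whether it can be removed for knots when $h\ge2$.

\subsubsection*{Method and relationship with earlier work}

In \cite[Theorems 8.4 and 8.8]{COT} and \cite[Theorem~2.9]{Cha}, surgery on circles and spheres is used to trade the height of a Whitney tower on a lagrangian against the depth of its duals in the derived series. There the first homology of the cobordism is kept fixed, and the resulting tower lies in an auxiliary 4-manifold. We carry this trade one step further, by also doing surgery on curves which link the slice disks or concordance annuli. This gives a tower of height $h+2$ on spheres. We then make its complement simply connected and use Freedman's theorem to remove all of the second homology. In the process the disks or annuli inherit the tower.

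The elementary moves we use are standard. Finger moves which simplify a fundamental group are due to Casson \cite{Cas}. Pushing down and contraction are from \cite{FQ}, and the exchange of capped surfaces for Whitney disks is the subject of \cite{Sch}.

For $h\le\frac12$ solvability is closely tied to classical invariants, and we make no claim of novelty in that range. In particular Martin \cite{Mar} classified $0$-solvable links and related them to Whitney towers of order two. Otto \cite{Ott} showed that Milnor's invariants of length less than $2^{n+2}$ vanish on $\cF_n$, just as they do on $\cW_{n+2}$. Davis \cite{Dav} showed that every link in a homology sphere is Whitney tower concordant, to any given height, to a link in $S^3$, using a homology cobordism as the ambient manifold. To our knowledge no converse to the above inclusions was known at higher levels.

Section~\ref{sec:setup} gives the definitions. Sections~\ref{sec:grow} and~\ref{sec:destab} develop the two main tools, which are applied to Whitney towers in Section~\ref{sec:tower} and to gropes in Section~\ref{sec:grope}.

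We work in the topological category. Manifolds are oriented, submanifolds are locally flat, and links are ordered and oriented. We use normal bundles, general position and transversality as in \cite[Chapters 8 and 9]{FQ}. For the equivalence of the smooth and topological versions of the notions studied here, see \cite[Remark~2.19]{Cha}. Throughout,
\[
h\in\tfrac12\Z_{\ge0},\qquad a=\lceil h\rceil,\qquad b=\lfloor h\rfloor,
\]
so that $b\le a\le b+1$. The derived series of a group $\pi$ is denoted by $\pi^{(k)}$.

\section{Whitney towers, gropes and solvable cobordism}\label{sec:setup}

We treat two settings together. In the \emph{slicing setting} there is one link $L$, the \emph{standard 4-manifold} is $D^4$, and the surfaces bounded by $L$ are disks. In the \emph{concordance setting} there are two links $L$ and $L'$, the standard 4-manifold is $S^3\times[0,1]$, and the surfaces are annuli joining corresponding components. Surfaces bounded by links are always framed, extending the zero framings.

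\subsection{Whitney towers and gropes}

Let $\cC_1$ be a collection of framed immersed surfaces in general position in a 4-manifold. For an integer $N\ge1$, a \emph{Whitney tower of height $N$} on $\cC_1$ consists of collections $\cC_1,\dots,\cC_N$. Here $\cC_{k+1}$ consists of framed immersed Whitney disks which pair all intersections and self-intersections of $\cC_k$, and whose interiors miss $\cC_1\cup\dots\cup\cC_k$. A tower of height $N+\frac12$ has one more collection $\cC_{N+1}$, which pairs the intersections of $\cC_N$, and whose interiors miss $\cC_1\cup\dots\cup\cC_{N-1}$. Members of $\cC_k$ have \emph{level} $k$, and members of $\cC_1$ are called \emph{bases}. When the bases are disks or annuli bounded by links, this is the height used in \cite{COT} and \cite[Definition~2.12]{Cha}.

A \emph{grope} is built from a connected framed embedded surface, its \emph{base}, by finitely many steps of the following kind. Each surface already present has a chosen symplectic basis of simple closed curves. Along one such curve $c$, attach an embedded connected surface with boundary $c$ whose interior misses everything constructed so far. We require it to be \emph{framed}: the normal direction of $c$ in the lower surface must extend to a nowhere zero normal field on the new surface. Surfaces of genus zero are allowed. A basis curve with nothing attached is a \emph{tip}. A \emph{cap} is a framed embedded disk attached along a tip in the same way.

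Every basis curve \emph{carries height $0$}. It \emph{carries height $k+1$} if a surface is attached to it and all basis curves of that surface carry height $k$. A grope has \emph{height $N$} if all basis curves of the base carry height $N-1$. It has \emph{height $N+\frac12$} if, in each dual pair of basis curves of the base, one carries height $N$ and the other carries height $N-1$. It is \emph{closed} if its base is closed. Links \emph{bound} or \emph{cobound} a grope of a given height if their components bound or cobound the bases of disjoint gropes of that height.

Two familiar tori will be used \cite[Chapters 1 and 2]{FQ}. The Clifford torus at a double point shows that, in the complement of a tower, a meridian of a Whitney disk is a commutator of meridians of the two sheets it pairs. In a grope, suppose a surface is attached along $c$, and take the normal circle bundle of the lower surface over a parallel of the curve dual to $c$. This torus shows that a meridian of the upper surface is a commutator of a meridian of the lower surface with another element. In both cases we conclude:
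\begin{equation}\label{eq:meridians}
\text{all meridians lie in the normal closure of the meridians of the bases.}
\end{equation}

\begin{lemma}\label{lem:parallel}
A grope has arbitrarily many disjoint parallel copies in any neighborhood. Any finite collection of parallel copies of the bases of a Whitney tower supports a tower of the same height, in any neighborhood of the original tower.
\end{lemma}

\begin{proof}
A neighborhood of a grope is modeled on a grope in $\R^3\times0\subset\R^4$, and we translate in the last coordinate.

Near a framed Whitney disk $\omega$ there are coordinates $(x,y,u,v)$ in which the two sheets are $\{y=v=0\}$ and $\{y=1-x^2,\ u=0\}$, and $\omega=\{0\le y\le 1-x^2,\ u=v=0\}$. We may assume that the copies of the first sheet lie at $v=\epsilon_i$ and those of the second at $u=\delta_j$. Their intersections are paired by the translates of $\omega$ to $(u,v)=(\delta_j,\epsilon_i)$. These are parallel copies of $\omega$ whose interiors miss all the sheets in the model. Proceed by induction on the level.
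\end{proof}

Suppose a surface $A$ meets a surface $B$ at a point $p$, and a closed framed surface $B^*$ meets $B$ in exactly one point. We can remove $p$ by joining $A$ to a parallel copy of $B^*$, with a tube along an arc in $B$. We call this \emph{tubing $A$ into $B^*$}. It does not change the normal Euler number of $A$.

\subsection{Solvable cobordism}

Let $W$ be a compact connected 4-manifold and $\pi=\pi_1(W)$. Write $\lambda_k$ and $\mu_k$ for the intersection and self-intersection forms on $H_2(W;\Z[\pi/\pi^{(k)}])$. Classes in this module are represented by \emph{$k$-surfaces}, that is, connected closed immersed surfaces whose fundamental groups map into $\pi^{(k)}$. We say that $W$ has an \emph{$h$-lagrangian with duals of size $r$} if there are $a$-surfaces $P_1,\dots,P_r$ and $b$-surfaces $Q_1,\dots,Q_r$ with
\[
\lambda_a(P_i,P_j)=0,\qquad \mu_a(P_i)=0,\qquad \lambda_b(P_i,Q_j)=\delta_{ij}.
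\]

\begin{definition}[{\cite[Section~8]{COT}, \cite[Definition~2.8 and Remark~2.10]{Cha}}]
\leavevmode
\begin{enumerate}
\item A link $L$ with vanishing linking numbers is \emph{$h$-solvable} if its zero-surgery $M$ bounds a spin $W$ such that $H_1(M)\to H_1(W)$ is an isomorphism, and $W$ has an $h$-lagrangian with duals of size $\frac12\rank H_2(W)$.
\item Let $E$ and $E'$ be the exteriors of $L$ and $L'$, with boundaries identified using meridians and zero-framed longitudes. A \emph{spin $h$-solvable cobordism} between them is a spin $W$ with $\partial W=E\cup_\partial-E'$ such that the inclusions induce $H_1(E)\cong H_1(W)\cong H_1(E')$, and $W$ has an $h$-lagrangian with duals of size $\frac12\rank H_2(W,E)$.
\end{enumerate}
\end{definition}

The following known result supplies the easier direction of Theorem~\ref{thm:tower}.

\begin{theorem}[{\cite[Theorems 8.11 and 8.12]{COT}, \cite[Corollary~2]{Sch}, \cite[Section~2]{Cha}}]\label{thm:known}
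Links which bound or cobound a grope of height $h+2$ in the standard 4-manifold also bound or cobound a Whitney tower of height $h+2$. A link bounding such a tower is $h$-solvable. Links cobounding such a tower have spin $h$-solvably cobordant exteriors.
\end{theorem}

For the last assertion see Theorems 2.9 and 2.13 and Remarks 2.11 and 2.18 of \cite{Cha}. The lagrangians constructed there consist of spheres with vanishing self-intersection, or of disjoint embedded tori, so the condition on $\mu_a$ holds.

\subsection{Geometric solutions}

It is convenient to put the slice disks or concordance annuli back into $W$.

\begin{definition}
A \emph{spin pair} $(V,C)$ consists of a compact connected spin 4-manifold $V$ with $H_1(V)=0$, having the same boundary as the standard 4-manifold, and disjoint framed embedded disks or annuli $C$ bounded by the given links.

A \emph{dual system} $(P,Q)$ consists of connected closed framed embedded surfaces $P_1,\dots,P_r$ and $Q_1,\dots,Q_r$, which are disjoint except that $P_i$ meets $Q_i$ transversely in one point.

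A \emph{geometric $h$-solution} is a spin pair together with a dual system in $V\sm C$ which represents a basis of $H_2(V)$, such that the $P_i$ are $a$-surfaces and the $Q_i$ are $b$-surfaces in $V\sm C$.
\end{definition}

The passage to embedded surfaces is well known (compare \cite{COT,CHL}). We include it because the last step of the proof is needed again.

\begin{lemma}\label{lem:geometric}
An $h$-solvable link, or a pair of links with spin $h$-solvably cobordant exteriors, has a geometric $h$-solution.
\end{lemma}

\begin{proof}
In the slicing setting, attach zero-framed 2-handles to $W$ along the meridians, and let $C$ be the cocores. In the concordance setting, thicken $\partial E\subset\partial W$ to $\partial E\times[0,1]$, attach a copy of $S^1\times D^2\times[0,1]$ for each component, and let $C$ be the cores. Call the result $V$. Then $H_1(V)=0$ and $H_2(W)\to H_2(V)$ is onto. The group $H_2(V)$ is isomorphic to $H_2(W)$ in the first setting and to $H_2(W,E)$ in the second. The intersection form of $V$ is even and $H_1(V)=0$, so $V$ is spin.

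Add local kinks to make the $P_i$ and $Q_i$ framed. This is possible since the form is even. The intersections and self-intersections of the $P_i$ now cancel in pairs over $\pi/\pi^{(a)}$. Remove each pair by adding a tube to one sheet along an arc in the other. One new basis curve is null-homotopic in $W$ and the other lies in $\pi^{(a)}$. So the $P_i$ become disjoint embedded $a$-surfaces. In the same way, add tubes to the $Q_j$ along arcs in the $P_i$, so that $P_i\cap Q_j$ consists of $\delta_{ij}$ points and the $Q_j$ remain $b$-surfaces.

Finally, remove all intersections and self-intersections of the $Q_j$ by tubing into the $P_i$. Since $a\ge b$, the $Q_j$ are still $b$-surfaces. The resulting dual system has a unimodular intersection matrix whose size is $\rank H_2(V)$, so it represents a basis.
\end{proof}

Classes $e_1,\dots,e_q\in H_2(V)$ form a \emph{lagrangian basis} if $\rank H_2(V)=2q$, $e_i\cdot e_j=0$ for all $i,j$, and there are classes $z_j$ with $e_i\cdot z_j=\delta_{ij}$.

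Surgery on a circle will always use a framing for which the spin structure extends. Surgery on $q$ disjoint circles in $V\sm C$ gives a new spin pair and raises the rank of $H_2$ by $2q$. The \emph{belt spheres} $0\times S^2\subset D^2\times S^2$ are disjoint, framed and embedded. They have algebraic duals: a parallel of each circle bounds a surface in the complement of all the circles, and this surface can be closed up by a disk $D^2\times\mathrm{pt}$.

\begin{lemma}\label{lem:exchange}
Let $(V,C)$ be a spin pair with a dual system $(P,Q)$ representing a basis of $H_2(V)$. Let $V_1$ be obtained by surgery on circles disjoint from $C\cup P\cup Q$, with belt spheres $S_1,\dots,S_q$. Let $T_i\subset V_1\sm C$ be disjoint framed embedded spheres homologous to the $Q_i$, and let $V_2$ be obtained by surgery on them. Then $(V_2,C)$ is a spin pair. Moreover, surfaces in $V_1\sm\bigcup T_i$ which are homologous in $V_1$ to $S_1,\dots,S_q$ represent a lagrangian basis of $H_2(V_2)$.
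\end{lemma}

\begin{proof}
The $P_i$ are algebraically dual to the $T_i$. Hence $H_1(V_2)=0$ and $H_2(V_2)=T^\perp/T$, where $T\subset H_2(V_1)$ is the span of the $T_i$. This is an even form of rank $2q$. Take algebraic duals $z_j$ of the $S_j$, and subtract multiples of the $P_i$ so that $z_j\in T^\perp$. They remain dual to the $S_j$, since $P_i\cdot S_j=0$.
\end{proof}

\section{Growing gropes on a dual system}\label{sec:grow}

A curve in the $k$th derived subgroup bounds a singular grope of height $k$. In this section we show that on a dual system such gropes can be chosen embedded and framed. The first point is that removing them does not affect the relevant part of the derived series.

\begin{lemma}\label{lem:negligible}
Let $\cK$ be a union of disjoint gropes, with closed or properly embedded bases, in a connected 4-manifold $Z$. Suppose that for each base there is a $b$-surface in $Z$ which meets $\cK$ transversely in exactly one point, lying on that base. Then the kernel of $\pi_1(Z\sm\cK)\to\pi_1(Z)$ lies in $\pi_1(Z\sm\cK)^{(b+1)}$.
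\end{lemma}

\begin{proof}
Write $G=\pi_1(Z\sm\cK)$. Let $K\subset G$ be the kernel, and let $H\subset G$ be the preimage of $\pi_1(Z)^{(b)}$. The map is onto, so $H=G^{(b)}K$. By \eqref{eq:meridians}, $K$ is normally generated by meridians of the bases. Each of these bounds a punctured $b$-surface in $Z\sm\cK$, so $K\subset[H,H]$. Therefore $H/G^{(b)}$ is perfect. It is also solvable, hence trivial. Thus $K\subset[H,H]=G^{(b+1)}$.
\end{proof}

\begin{proposition}\label{prop:grow}
Let $(P,Q)$ be a dual system of $b$-surfaces in a connected 4-manifold $Z$, and let $\pi=\pi_1(Z)$.
\begin{enumerate}
\item Choose a symplectic basis on each $P_i$, and for each basis curve $c$ choose an integer $k(c)\le b+1$ with $c\in\pi^{(k(c))}$. Then the $P_i$ are the bases of disjoint gropes $\cP$ in which each $c$ carries height $k(c)$, and $\cP\cap Q=P\cap Q$.
\item Let $Q'$ be obtained from $Q$ by adding tubes, possibly none, along arcs disjoint from $\cP$. Choose basis curves $c$ on $Q'$ and integers $k(c)$ as in \textup{(1)}. Then the $Q'_i$ are the bases of disjoint gropes $\cQ$ in which each $c$ carries height $k(c)$, and $\cP\cap\cQ=P\cap Q$.
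\end{enumerate}
\end{proposition}

\begin{proof}
We attach one surface at a time, first completing $\cP$ and then building $\cQ$. Let $\cP\cup\cQ$ denote the configuration at any moment, where $\cQ=Q$ while $\cP$ is being built.

We claim that the kernel of $\pi_1(Z\sm(\cP\cup\cQ))\to\pi$ lies in the $(b+1)$st derived subgroup. Apply Lemma~\ref{lem:negligible} first to $\cP\subset Z$, using the original surfaces $Q_i$. It follows that parallel copies of the $P_i$ are $b$-surfaces in the exterior of $\cP$. Use these to apply the lemma again, to the part of $\cQ$ in that exterior. Each of the two surjections induces an isomorphism modulo the $(b+1)$st derived subgroups, which proves the claim.

Now let $c$ be a tip with $c\in\pi^{(k)}$, where $1\le k\le b+1$. By induction it is enough to attach to $c$ a framed embedded surface whose fundamental group maps into $\pi^{(k-1)}$.

By the claim, a push-off of $c$ lies in the $k$th derived subgroup of the complement of $\cP\cup\cQ$. So $c$ bounds an immersed surface $\Sigma$ whose interior misses $\cP\cup\cQ$, and whose fundamental group maps into $\pi^{(k-1)}$. Correct the framing by boundary twisting \cite[Section~1.3]{FQ}. This introduces intersections with the surface containing $c$.

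Push these intersections, and all self-intersections of $\Sigma$, down to the base \cite[Section~2.5]{FQ}. The guiding arcs can avoid the other attaching curves, since the complement of a symplectic basis is connected. Now $\Sigma$ is embedded and framed, and its interior meets the configuration only in the base of the grope containing $c$.

Remove these intersections by tubing $\Sigma$ into the dual base. This is $Q_i$ while we build $\cP$, and $P_i$ while we build $\cQ$. By Lemma~\ref{lem:parallel}, the parallel copies used are disjoint, and each meets the configuration only in the point removed by the tubing. They are $b$-surfaces and $b\ge k-1$, so the fundamental group of the new $\Sigma$ still maps into $\pi^{(k-1)}$.
\end{proof}

\section{Returning to the standard 4-manifold}\label{sec:destab}

The main result of this section transfers a tower or grope from a lagrangian to the surfaces bounded by the links. It requires no hypothesis on the homology or the fundamental group of $V\sm C$.

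\begin{theorem}\label{thm:destab}
Let $(V,C)$ be a spin pair and let $N\ge1$ be a half-integer or an integer. Suppose that $\cK\subset V\sm C$ is either
\begin{enumerate}
\item[(I)] a Whitney tower of height $N$ on framed immersed spheres, or
\item[(II)] a union of disjoint closed gropes of height $N$,
\end{enumerate}
and that the bases of $\cK$ represent a lagrangian basis of $H_2(V)$. Then in the standard 4-manifold the links bound or cobound a Whitney tower of height $N$ in case \textup{(I)}, and a grope of height $N$ in case \textup{(II)}.
\end{theorem}

We use the disk embedding theorem in the following form.

\begin{theorem}[{\cite{Fre}, \cite[Theorem~5.1A]{FQ}, \cite{PRT}}]\label{thm:det}
Let $X$ be a simply connected 4-manifold. Let $f_1,\dots,f_q$ be framed immersed disks with disjointly embedded boundaries in $\partial X$. Let $g_1,\dots,g_q$ be framed immersed spheres with $f_i\cdot g_j=\delta_{ij}$ and $g_i\cdot g_j=0$ for all $i,j$. Then there are disjoint framed embedded disks with the same framed boundaries as the $f_i$, and these have geometrically dual immersed spheres.
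\end{theorem}

\subsection{The complement of $\cK$}

Let $X$ be the complement in $V$ of an open regular neighborhood of $\cK$. Note that $X$ contains $C$. Let $e_1,\dots,e_q\in H_2(V)$ be the classes of the bases.

\begin{lemma}\label{lem:homology}
The group $\pi_1(X)$ is perfect, and each $e_i$ lies in the image of $H_2(X)$.
\end{lemma}

\begin{proof}
The group $H_1(\cK)$ is free, and $H_2(\cK)$ is freely generated by the bases. Indeed, each intersection point adds a free generator to $H_1$, and each Whitney disk or higher grope surface is attached along a member of a basis of $H_1$. So $H^2(\cK)\cong\Z^q$. By excision and duality there is an exact sequence
\[
H_2(X)\to H_2(V)\to H^2(\cK)\to H_1(X)\to H_1(V)=0,
\]
in which the second map is $x\mapsto(x\cdot e_1,\dots,x\cdot e_q)$. This map is onto, and it vanishes on each $e_i$.
\end{proof}

\begin{lemma}\label{lem:simply}
In proving Theorem~\ref{thm:destab}, we may assume that $X$ is simply connected.
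\end{lemma}

\begin{proof}
\textbf{Case (I).} Do surgery on circles in $V\sm(C\cup\cK)$ which generate $\pi_1(V)$, and add the belt spheres to the bases of $\cK$. The hypotheses persist, and now $V$ is simply connected. By Lemma~\ref{lem:homology} and \eqref{eq:meridians}, the group $G=\pi_1(X)$ is perfect and is normally generated by meridians of level one.

Recall the effect of a finger move along an arc joining two sheets. Let $m,m'\in G$ be the meridians at its two ends, based using the arc. The move adds the relation $[m,m']=1$ to $G$ \cite{Cas}. Suppose instead that we also add to $\cK$ the small embedded Whitney disk which undoes the move. Then the complement is that of the old $\cK$ together with the arc, so $G$ is unchanged. The meridian of the new disk is $[m,m']$, up to conjugation and inversion. The arcs can always be chosen disjoint from $C$.

Suppose that $G$ is normally generated by meridians of level $k$, where $k<\lceil N\rceil$. Since $G$ is finitely generated, it is generated by finitely many conjugates $m_1,\dots,m_s$ of such meridians. For each pair $m_i,m_j$, do the corresponding finger move between level $k$ surfaces, and add its Whitney disk at level $k+1$. We still have a tower of height $N$, and $G$ is unchanged. The new meridians normally generate $[G,G]=G$.

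By induction we may assume that $G$ is normally generated by meridians of the top level $\lceil N\rceil$. Do the same finger moves at this level, but add no Whitney disks. This is allowed, since intersections among the top level surfaces are unrestricted. The new group is an abelian quotient of the perfect group $G$, so it is trivial.

\smallskip
\textbf{Case (II).} Let $n=\lceil N\rceil$. The group $\pi_1(X\sm C)$ maps onto the perfect group $\pi_1(X)$, and hence so does each of its derived subgroups. Choose disjoint circles $\gamma_j$ in $X\sm C$ which lie in $\pi_1(X\sm C)^{(n)}$ and generate $\pi_1(X)$. Do surgery on them. Let $V'$ and $X'$ be the results, and let $S_j$ be the belt spheres. Then $X'$ is simply connected.

A parallel of $\gamma_j$ bounds an immersed surface in $X\sm C$, missing all the circles, whose fundamental group maps into the $(n-1)$st derived subgroup. Close it up by a disk in the surgered region. We obtain $(n-1)$-surfaces $R_j$ in $X'\sm C$ such that $R_j\cap S_l$ consists of $\delta_{jl}$ points. As in the proof of Lemma~\ref{lem:geometric}, add kinks and tube into the $S_l$ so that $(R,S)$ becomes a dual system. By Proposition~\ref{prop:grow}(1), applied in $X'\sm C$, the $R_j$ are bases of disjoint closed gropes of height $n$ which meet the $S_l$ only in $R\cap S$. Discard surfaces if necessary to get height $N$, and add these gropes to $\cK$.

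The bases again represent a lagrangian basis. The $S_j$ are duals for the new bases, and the old duals can be corrected by multiples of the $S_j$. The meridian of $R_j$ bounds the punctured sphere $S_j$ in the complement of all the gropes. By \eqref{eq:meridians}, removing the new gropes from $X'$ does not change its fundamental group, which is trivial.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:destab}}

Assume that $X$ is simply connected. Then so is $V$. The neighborhood of $\cK$ contains a normal disk to the $i$th base, meeting $\cK$ in one point, with boundary on $\partial X$. This boundary also bounds an immersed disk $f_i$ in $X$. The two disks form a sphere. Its normal Euler number is even since $V$ is spin, so we can add kinks to $f_i$ to make the sphere framed.

By Lemma~\ref{lem:homology} and the Hurewicz theorem, $e_j$ is represented by an immersed sphere $g_j$ in $X$, which we may take to be framed. We have $f_i\cdot g_j=\delta_{ij}$ and $g_i\cdot g_j=0$. Apply Theorem~\ref{thm:det}, and close up the resulting disks by the normal disks. We obtain disjoint framed embedded spheres $T_1,\dots,T_q$ in $V$. Each $T_i$ meets $\cK$ in exactly one point, on the $i$th base. The geometrically dual spheres show that $V\sm\bigcup T_i$ is simply connected.

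Let $V^*$ be obtained from $V$ by surgery on the $T_i$. It is simply connected, and $H_2(V^*)=0$ since $\rank H_2(V)=2q$. By the topological Poincar\'e conjecture and the annulus theorem in dimension four \cite{Fre,FQ}, $V^*$ is homeomorphic to the standard 4-manifold. We may take the homeomorphism to be the identity on the boundary, since orientation preserving homeomorphisms of $S^3$ are isotopic to the identity.

Make $C$ transverse to the $T_i$. Remove every point of $C\cap T_i$ by tubing $C$ into the $i$th base of $\cK$, along disjoint arcs in $T_i$. The resulting surfaces $C^*$ are framed and miss the $T_i$.

In case (I), $C^*$ consists of immersed disks or annuli, and all their intersections lie in the parallel copies of the bases. By Lemma~\ref{lem:parallel} they support a Whitney tower of height $N$ near $\cK$. In case (II), we use parallel copies of the entire gropes, and then the components of $C^*$ are the bases of disjoint gropes of height $N$. In both cases the whole configuration misses the $T_i$, so it lies in $V^*$. \qed

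\section{Whitney tower concordance}\label{sec:tower}

We need one local move. It is the contraction and push-off of \cite[Section~2.3]{FQ}, with the resulting Whitney disks recorded as in \cite{Sch}.

\begin{lemma}\label{lem:contract}
Let $\Sigma$ be a framed embedded punctured torus with two caps, whose interiors are disjoint from each other and from $\Sigma$. Suppose that other framed surfaces, disjoint from $\Sigma$, meet the caps transversely in sheets $A_1,\dots,A_r$ and $B_1,\dots,B_s$ respectively. Inside a 4-ball neighborhood of the capped torus, we can replace $\Sigma$ by a framed embedded disk $\Delta$, and replace the sheets by framed disks, without changing any framed boundary, so that the following hold.
\begin{enumerate}
\item The disk $\Delta$ misses all the sheets.
\item Each $A_i$ meets each $B_j$ in two points, and the sheets have no other intersections.
\item These points are paired by disjoint framed embedded Whitney disks. Their interiors miss the sheets, and each meets $\Delta$ once.
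\end{enumerate}
\end{lemma}

\begin{proof}
A regular neighborhood of the capped torus is a 4-ball. In its boundary, $\partial\Sigma$ and the boundaries of normal disks to the two caps form the zero-framed Borromean rings. The Borromean rings bound the standard Whitney tower of order one (see for instance \cite{CST12}). It consists of three framed embedded disks $A$, $B$, $\Delta$ and a framed embedded Whitney disk pairing the two points of $A\cap B$. The only further intersection is one point between this Whitney disk and $\Delta$. The boundaries of the $A_i$ and $B_j$ are zero-framed parallels of $\partial A$ and $\partial B$. Take parallel copies of $A$ and $B$ as in the proof of Lemma~\ref{lem:parallel}.
\end{proof}

\begin{theorem}\label{thm:tower}
Let $h\in\frac12\Z_{\ge0}$.
\begin{enumerate}
\item A link is $h$-solvable if and only if it bounds a Whitney tower of height $h+2$ in $D^4$. That is, $\cF_h=\cW_{h+2}$.
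\item Two links are height $h+2$ Whitney tower concordant if and only if their exteriors are spin $h$-solvably cobordant.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:known} and Lemma~\ref{lem:geometric}, it suffices to construct a tower from a geometric $h$-solution $(V,C,P,Q)$. Since $a\le b+1$, Proposition~\ref{prop:grow} applies in $V\sm C$. It extends the $P_i$ to closed gropes $\cP$ of height $a+1$ and the $Q_i$ to closed gropes $\cQ$ of height $b+1$, with $\cP\cap\cQ=P\cap Q$.

\smallskip
\textbf{Step 1: creating caps.} Push each tip $c$ off its surface along a normal field, chosen so that the push-offs and their traces are disjoint away from the gropes. The push-off has a framing consisting of the normal to $c$ in the surface, the direction of the push, and their orthogonal complement. Adding a full twist to the direction of the push changes this framing by the generator of $\pi_1(SO(3))$. So we can choose the direction such that surgery with this framing preserves the spin structure.

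Do these surgeries, and call the result $V_1$. The trace of each push, together with a disk $D^2\times\mathrm{pt}$, is a framed embedded cap for the tip. The caps are disjoint from $C$, and their interiors are disjoint from each other and from the gropes. Each cap meets its own belt sphere once and misses the other belt spheres. We regard the belt spheres as level one of a Whitney tower.

\smallskip
\textbf{Step 2: contracting the gropes.} Suppose that the caps on the top surfaces of one of the gropes meet the tower only in surfaces of level $k$, and that the rest of the grope misses the tower. Each top surface is a planar surface with punctured tori attached. Apply Lemma~\ref{lem:contract} to each of these tori, and put the new Whitney disks at level $k+1$. All new intersections of level $k$ are paired. The top surfaces become framed embedded disks meeting the tower only at level $k+1$. These serve as caps for the surfaces below them.

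Starting from $k=1$, repeat this until the bases have been contracted, choosing the tori in the bases away from $P\cap Q$. Then $P_i$ and $Q_i$ have become framed embedded spheres $\Sigma_i$ and $T_i$, which form a dual system. The sphere $\Sigma_i$ meets the tower only at level $a+2$, and $T_i$ meets it only at level $b+2$. The parts of the tower coming from different gropes are disjoint. At this point the interior of every Whitney disk misses the rest of the tower. All changes took place in 4-balls disjoint from $C$, so the homology classes of the belt spheres are unchanged, and $T_i$ is homologous to $Q_i$.

\smallskip
\textbf{Step 3: removing the spheres.} Remove each intersection of a level $b+2$ disk with $T_i$ by tubing that disk into $\Sigma_i$. It remains a framed Whitney disk. The copies of the $\Sigma_i$ are disjoint from each other, so the only new intersections are between disks of level $b+2$ and disks of level $a+2$.

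If $a=b$, these are intersections within the top level of a tower of height $b+2$. If $a=b+1$, they are intersections between levels $b+2$ and $b+3$, which are allowed in a tower of height $b+2+\frac12$. In both cases we have a Whitney tower of height $h+2$ on framed immersed spheres, disjoint from $C$ and from the $T_i$.

Do surgery on the $T_i$. By Lemma~\ref{lem:exchange} we obtain a spin pair in which the bases of this tower represent a lagrangian basis. Theorem~\ref{thm:destab}(I) completes the proof.
\end{proof}

\section{Grope concordance}\label{sec:grope}

\subsection{A homological criterion}

A grope of height $h+2$ has a first stage, which has no counterpart in the construction above. To produce it we need one more condition on the duals.

\begin{theorem}\label{thm:criterion}
Let $(V,C,P,Q)$ be a geometric $h$-solution and let $\pi=\pi_1(V\sm C)$. Suppose that each $Q_i$ represents zero in $H_2(\pi/\pi^{(b+1)})$. Then the links bound or cobound a grope of height $h+2$ in the standard 4-manifold.
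\end{theorem}

\begin{proof}
By Proposition~\ref{prop:grow}(1), extend the $P_i$ to closed gropes $\cP_i$ of height $a+1$ in $V\sm C$.

\smallskip
\textbf{Step 1: choosing a basis on the duals.} Let $\Gamma=\pi/\pi^{(b+1)}$. The oriented bordism group $\Omega_2(B\Gamma)$ equals $H_2(\Gamma)$. Hence the map $Q_i\to B\Gamma$ extends over a compact connected 3-manifold bounded by $Q_i$. Write this manifold as the union of $Q_i\times[0,1]$, some 1-handles, and a handlebody. Add tubes to $Q_i$ along disjoint arcs in $V\sm(C\cup\cP)$ which represent the same classes over $\Gamma$ as the cores of the 1-handles.

The resulting surface $Q_i'$ is homologous to $Q_i$, and its map to $B\Gamma$ extends over the handlebody. So it has a symplectic basis $\{x_l,y_l\}$ with $y_l\in\pi^{(b+1)}$. We let $l$ run over the basis pairs of all the $Q_i'$. By Proposition~\ref{prop:grow}(2), attach surfaces so that each $y_l$ carries height $b+1$. Nothing is attached to the $x_l$.

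\smallskip
\textbf{Step 2: making the duals spherical.} As in Step 1 of the proof of Theorem~\ref{thm:tower}, do surgery on push-offs of the $x_l$. In the new manifold $V_1$, the curve $x_l$ has a framed cap $D_l$ meeting the belt sphere $S_l$ in one point $p_l$. Thicken it to $D_l\times[-1,1]$, so that $\partial D_l\times[-1,1]$ is an annulus around $x_l$ in $Q'$, and $S_l$ meets the thickening in $p_l\times[-1,1]$. Replace these annuli by the disks $D_l\times\{\pm1\}$. This turns the $Q_i'$ into disjoint framed embedded spheres $T_i$, homologous to the $Q_i$. The sphere $T_i$ meets $\cP$ in one point, on $P_i$. The sphere $S_l$ meets $\bigcup T_i$ in the two points $p_l\times\{\pm1\}$, which have opposite signs.

Choose an arc in $D_l$ from $p_l$ to $x_l\cap y_l$. Its product with $[-1,1]$ is a rectangle, one side of which lies on $y_l$. Glue this rectangle to the surface attached along $y_l$. We get a grope $B_l$ of height $b+1$, whose boundary consists of the arc $p_l\times[-1,1]$ in $S_l$ and an arc $\tau_l$ in one of the $T_i$. Its interior misses the $S_l$, the $T_i$, $\cP$ and $C$, and the $B_l$ are disjoint.

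The normal to $y_l$ in $Q'$ extends over the surface attached along $y_l$, because that surface is framed. Extend it over the rectangle by the normal to the chosen arc in $D_l$. The resulting field is tangent to $T_i$ along $\tau_l$ and normal to $S_l$ along $p_l\times[-1,1]$. Thus the base of $B_l$ satisfies the framing condition for a Whitney disk.

\smallskip
\textbf{Step 3: turning the belt spheres into gropes.} Add a tube to $S_l$ along $\tau_l$, using the normal circles of $T_i$. The result is a framed embedded torus $F_l$, homologous to $S_l$ and disjoint from all the $T_i$. It has a symplectic basis $\alpha_l,\beta_l$, where $\alpha_l$ is a meridian of $T_i$ and $\beta_l$ runs once along the tube.

The curve $\beta_l$ bounds the part of $B_l$ outside the tube. The normal to $\beta_l$ in $F_l$ is orthogonal to the field described in Step~2, so this attachment is framed. Hence $\beta_l$ carries height $b+1$.

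The curve $\alpha_l$ bounds a framed normal disk of $T_i$, meeting $T_i$ once. Tube this disk into a parallel copy of the entire grope $\cP_i$. For this use a thinner tube, along an arc in $T_i$ which leaves $\tau_l$ and then avoids all of the arcs $\tau_{l'}$. These arcs can be chosen disjoint for different $l$. Then $\alpha_l$ carries height $a+1$.

The $F_l$ are now the bases of disjoint closed gropes of height $h+2$, which miss $C$ and the $T_i$. Do surgery on the $T_i$. By Lemma~\ref{lem:exchange}, the $F_l$ represent a lagrangian basis in the resulting spin pair. Theorem~\ref{thm:destab}(II) completes the proof.
\end{proof}

\subsection{Comparison of the filtrations}

For knots the hypothesis of Theorem~\ref{thm:criterion} can be arranged at the metabelian level, by changing $C$.

\begin{lemma}\label{lem:metabelian}
Suppose that a knot, or a pair of knots, has a geometric $h$-solution with $h\le1.5$. Then it has one satisfying the hypothesis of Theorem~\ref{thm:criterion}.
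\end{lemma}

\begin{proof}
A basis of $H_2(V)$ is represented in $V\sm C$, so $H_1(V\sm C)\cong\Z$, generated by a meridian $\mu$ of $C$. If $b=0$, then $H_2(\pi/\pi^{(1)})=H_2(\Z)=0$ and there is nothing to prove.

Suppose $b=1$. Let $A=\pi^{(1)}/\pi^{(2)}$. It is a finitely generated $\Z[t^{\pm1}]$-module, where $t$ acts by conjugation by $\mu$. Since $H_1(\pi)\cong\Z$, multiplication by $1-t$ on $A$ is onto, and hence bijective. The determinant trick gives $\delta\in\Z[t^{\pm1}]$ with $\delta(1)=1$ and $\delta A=0$. The Wang sequence identifies $H_2(\pi/\pi^{(2)})$, naturally, with the coinvariants $(\bigwedge^2_\Z A)_t$.

Write $\delta(t^{-1})=1-(1-t)f(t)$, where $f=\sum_kc_kt^k$. Let $m_1,\dots,m_s$ generate $A$ as a module, and choose $u_j\in\pi^{(1)}$ with $(1-t)[u_j]=m_j$. Take $s$ unknotted 2-spheres in disjoint small balls missing $C\cup P\cup Q$. Removing them changes $\pi$ to the free product $\pi*\langle z_1,\dots,z_s\rangle$, where the $z_j$ are their meridians. Put
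\[
g_j=z_j\mu^{-1},\qquad w_j=u_j\prod_k\mu^kg_j^{c_k}\mu^{-k}.
\]
Join the $j$th sphere to $C$ by a tube along an arc which represents $w_j$ and misses $P\cup Q$. The result $\widetilde C$ is again a framed disk or annulus, and $\widetilde\pi=\pi_1(V\sm\widetilde C)$ is obtained from the free product by adding the relations $z_j=w_j\mu w_j^{-1}$. The fundamental groups of the $P_i$ and $Q_i$ map to $\widetilde\pi$ through $\pi$. So $(V,\widetilde C,P,Q)$ is a geometric $h$-solution, and it suffices to show that $H_2(\pi/\pi^{(2)})\to H_2(\widetilde\pi/\widetilde\pi^{(2)})$ is zero.

In $\widetilde A=\widetilde\pi^{(1)}/\widetilde\pi^{(2)}$, the relation $g_j=w_j\mu w_j^{-1}\mu^{-1}$ reads $g_j=m_j+(1-t)f(t)g_j$. That is, $m_j=\delta(t^{-1})g_j$. In $(\bigwedge^2_\Z\widetilde A)_t$ we have $t^{-1}x\wedge y=x\wedge ty$. Therefore, for every $m\in A$ and every $k$,
\[
t^km_j\wedge m=\delta(t^{-1})t^kg_j\wedge m=t^kg_j\wedge\delta(t)m=0 .
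\]
These elements generate the image of $(\bigwedge^2_\Z A)_t$.
\end{proof}

\begin{theorem}\label{thm:grope}
Let $h\in\frac12\Z_{\ge0}$.
\begin{enumerate}
\item Every $(h+\frac12)$-solvable link bounds a grope of height $h+2$ in $D^4$. Two links with spin $(h+\frac12)$-solvably cobordant exteriors are height $h+2$ grope concordant.
\item For knots and $h\le1.5$, the same holds with $h$ in place of $h+\frac12$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Lemma~\ref{lem:geometric} there is a geometric $(h+\frac12)$-solution. If $h=n$ is an integer, its dual system consists of $(n+1)$-surfaces $P_i$ and $n$-surfaces $Q_i$, and we exchange their names. If $h=n+\frac12$, both families consist of $(n+1)$-surfaces. In either case we obtain a geometric $h$-solution in which the $Q_i$ are $(b+1)$-surfaces. Their maps to $B(\pi/\pi^{(b+1)})$ are null-homotopic, so Theorem~\ref{thm:criterion} applies.

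(2) Combine Lemmas~\ref{lem:geometric} and~\ref{lem:metabelian} with Theorem~\ref{thm:criterion}.
\end{proof}

Together with Theorems~\ref{thm:known} and~\ref{thm:tower}, this gives the following.

\begin{corollary}
For links with any fixed number of components, $\bigcap_h\cG_h=\bigcap_h\cW_h=\bigcap_h\cF_h$. For knots and $h\le1.5$, we have $\cG_{h+2}=\cW_{h+2}=\cF_h$.
\end{corollary}

\begin{remark}\label{rem:sharp}
Theorem~\ref{thm:grope}(2) does not extend to links, by a known family of examples (compare \cite{Ott}). Let $n\ge0$ be an integer. Start with the Hopf link and replace every component by its Bing double, $n+1$ times in succession. Each round raises the height of the evident Whitney tower by one, as in Lemma~\ref{lem:contract}, so the resulting link lies in $\cW_{n+2}=\cF_n$. It has a nonzero Milnor invariant of length $2^{n+2}$ \cite{Coc}. On the other hand, a grope of height $n+2$ has class $2^{n+2}$, and a link bounding disjoint gropes of class $k$ has vanishing Milnor invariants of length at most $k$ \cite{Sch,CST14}. So this link is not in $\cG_{n+2}$.
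\end{remark}

\end{document}
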